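\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bV}{\mathbb V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\oH}{\overline{\mathcal H}}
\newcommand{\oV}{\overline{\mathcal V}}
\newcommand{\ol}{\bar\lambda}
\newcommand{\wX}{\widetilde X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
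\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title[Compact moduli of Calabi--Yau pairs]
{Compact moduli of Calabi--Yau pairs\\ with a group of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study stable pair compactifications of moduli of Calabi--Yau pairs of any dimension, polarized by boundary components and by fixed divisors of automorphisms. We prove that they are dominated by toroidal models, and are semitoroidal when the moduli space is an arithmetic quotient. The same holds for K-moduli compactifications, and for K3 surfaces polarized by arbitrary constant cycle curves.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,B)$ be a complex projective log canonical pair with $K_X+B\sim_\bQ0$, and let $G$ be a finite group of its automorphisms. We allow $B=0$ and $G=1$. An effective ample divisor $R$ containing no log canonical center gives a stable pair $(X,B+\epsilon R)$, and hence a KSBA compactification of the moduli space. Write $M^+$ for its normalization. In most of the paper we assume:
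\begin{equation}\label{eq:fix}\tag{fix}
\parbox{0.8\textwidth}{$R$ is $G$-invariant, and each of its components lies in $\Supp B$ or is fixed pointwise by some $g\ne1$ in $G$.}
\end{equation}
If $(X,B)$ is klt and $R\le B$, then $(X,B-\epsilon R)$ is a K-stable log Fano pair, and K-moduli theory gives a second normal compactification $M^-$.

The basic example is a K3 surface with a nonsymplectic automorphism fixing a curve $R$ of genus at least $2$, after contracting the curves disjoint from $R$. Alexeev, Engel and Han \cite{AEH} proved that this $R$ is recognizable and that $M^+$ is a semitoroidal compactification of the period space $\bD/\Gamma$. Their proof rests on the families of Kulikov surfaces of Alexeev--Engel \cite{AE1}, which are special to K3 surfaces.

Theorem~\ref{thm:main}, our main result, covers every divisor satisfying \eqref{eq:fix}. There is no restriction on the dimension, on the rational coefficients of $B$, or on the period domain. Let $(S,D)$ be a simple normal crossing model of the moduli space such that the periods of the volume form are defined on $S\setminus D$ and are unipotent along $D$ (Definition~\ref{def:model}). The pairs themselves may degenerate along other divisors, such as the discriminant, meeting $D$ in any way. We prove:
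\begin{enumerate}
\item The maps $S\dashrightarrow M^\pm$ are regular on $S\setminus D$ and are resolved by a toroidal blowup of $(S,D)$.
\item The resolved maps contract every curve along which the nilpotent orbit is constant.
\item If the periods identify the moduli space birationally with an arithmetic quotient $\bD/\Gamma$ (Definition~\ref{def:unif}), then $M^+$ and $M^-$ are semitoroidal.
\end{enumerate}

We also obtain two new statements about K3 surfaces. First, in all the cases of the theorem of \cite{AEH}, the K-moduli compactification of the quotient surfaces is semitoroidal (Corollary~\ref{cor:K3}). Second, the automorphism can be dispensed with: $M^+$ is semitoroidal whenever $R$ is made of \emph{constant cycle curves} (Theorem~\ref{thm:ccc}). This contains the theorem of \cite{AEH} on fixed curves and that of \cite{AE1} on rational curves, and it applies to the flex divisor in every degree. Alexeev and Engel \cite{AE3} predicted that such divisors are recognizable. Proposition~\ref{prop:kulikov} verifies for them the criterion for recognizability used in \cite{AEH}.

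The proofs replace Kulikov models by an infinitesimal Torelli theorem on the boundary, Theorem~\ref{thm:rigid}: an slc Calabi--Yau limit does not move in a direction in which its limit period does not move. For families of klt pairs this is due to Ambro \cite{Amb}, following Kawamata. We use his idea of lifting a vector field with poles along the zeros of the volume form. The sandwich between toroidal and Baily--Borel compactifications comes from \cite{AE1}, and the use of log discrepancies to detect it from Odaka \cite{Oda}.

Later work on the theorem of \cite{AEH} has identified the semifans: for involutions in \cite{AE2}, extending \cite{AET}, and for the maximal families of order $3$ and one family of order $4$ in \cite{ADH}. The space $M^-$ was known to be semitoroidal in particular cases, notably plane sextics and $(4,4)$-curves \cite{ADL1,ADL2}. Blum and Liu \cite{BL} showed that, in the setting of \cite{AEH}, both $M^\pm$ map to the Baily--Borel compactification. Baily--Borel compactifications of general Calabi--Yau moduli were constructed in \cite{BFMT}. So the new part of our theorem is the toroidal half of the sandwich. We do not compute the semifans, and we do not remove the normalization.

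Section~\ref{sec:periods} fixes the Hodge-theoretic setting, and Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:quot} applies it to K3 surfaces, their quotients, and examples of higher dimension. Section~\ref{sec:ext} treats constant cycle curves and polarizations by line bundles. The ground field is $\bC$.

\section{Periods of Calabi--Yau pairs}\label{sec:periods}

\subsection{Notations}
A \emph{Calabi--Yau pair} is a connected projective slc pair $(X,B)$ with $B$ an effective $\bQ$-divisor and $K_X+B\sim_\bQ0$. A \emph{family} of such pairs over a reduced base $T$ is a projective locally stable morphism \cite{Kol23} with $K_{X/T}+B\sim_{\bQ,T}0$.

Suppose that $T$ is smooth, $E\subset T$ is a smooth divisor, and the general fiber is normal. Then $(X,B+X_E)$ is lc and $(X_E,B_E)$ is slc \cite[Thm.~4.54]{Kol23}. In particular $X_E$ is $S_2$, its singularities in codimension one are nodes, and $B$ avoids the generic points of the nodal locus.

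The \emph{canonical extension} of a quasi-unipotent local system is Deligne's extension whose residues have eigenvalues in $[0,1)$. It is an exact functor, so local subsystems give subbundles. For unipotent local systems it commutes with pullback.

\subsection{The volume form}
Fix a family $(X,B)\to W$ of normal Calabi--Yau pairs of dimension $d$ over a smooth irreducible variety. Let a finite group $G$ act on it over $W$, faithfully on each fiber. We freely replace $W$ by an \'etale cover of a dense open subset.

Choose $m>0$ and a nowhere vanishing section $\eta$ of $\cO_X(m(K_{X/W}+B))$. Let $\wX\to X$ be the normal, possibly disconnected, $\mu_m$-cover on which $\eta=\omega^m$ for a relative $d$-form $\omega$. Let $\wX^\circ$ be the preimage of the smooth locus of $X\setminus\Supp B\to W$. The groups $H^d(\wX^\circ_w,\bC)$ form a local system $\bH$. Since the pairs are lc, $\omega$ is a logarithmic form, so its class is nonzero. It spans a line bundle
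\[
\lambda\subset\bH\otimes\cO_W,
\]
and $\lambda^m$ is the direct image of $\cO_X(m(K_{X/W}+B))$.

\subsection{Period models}

\begin{definition}\label{def:model}
A \emph{period model} consists of:
\begin{enumerate}
\item a smooth projective variety $S$, a simple normal crossing divisor $D$, and a dominant generically finite morphism $q\colon W\to S\setminus D$;
\item a local system $\bV$ on $S\setminus D$, unipotent along $D$, and a line subbundle $\ol$ of its canonical extension $\oV$;
\item an embedding $q^*\bV\subset\bH$ taking $q^*\ol$ to $\lambda$.
\end{enumerate}
\end{definition}

Period models always exist. Indeed, pass to a finite cover of $W$ on which $\bH$ is unipotent at infinity, compactify, and blow up the boundary until $\lambda$ extends to a subbundle. But $S\setminus D$ can usually be taken much larger than $W$. If $\bV$ is a summand of a polarized integral variation of Hodge structure and $\lambda$ is its top Hodge bundle, then $\ol$ exists automatically \cite{Sch}.

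Near a point of $D$ let $N_1,\dots,N_k$ be the logarithms of monodromy, and trivialize $\oV$ by the usual twisted flat frame. The \emph{nilpotent orbit} at a point $c$ of the corresponding stratum is $\exp(\sum\bC N_i)\cdot\ol_c$. We count $S\setminus D$ as a stratum, with $k=0$.

\begin{definition}\label{def:unif}
Let $\bD$ be a Hermitian symmetric domain and $\Gamma$ an arithmetic group. The family is \emph{uniformized by $\bD/\Gamma$} if, for some neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, there are a dominant generically finite morphism $q\colon W\to\bD/\Gamma'$ and a complex summand $\bV$ of a homogeneous polarized integral variation of Hodge structure on $\bD/\Gamma'$ such that:
\begin{enumerate}
\item the top Hodge bundle of $\bV$ is a line bundle, and is a positive rational multiple of $K_\bD$ as a homogeneous bundle;
\item some embedding $q^*\bV\subset\bH$ takes this line bundle to $\lambda$.
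\end{enumerate}
\end{definition}

In this case every smooth projective toroidal compactification \cite{AMRT} of $\bD/\Gamma'$ with simple normal crossing boundary is a period model. On it, $\ol$ is the pullback of an ample $\bQ$-line bundle on the Baily--Borel compactification \cite{Mum77}.

\section{Stable pair compactifications}\label{sec:main}

\subsection{Complete moduli of Calabi--Yau pairs}

\begin{definition}
A \emph{Calabi--Yau compactification} is a normal irreducible algebraic stack $\cM$ of finite type, with affine diagonal and a projective good moduli space $M$, together with a family of Calabi--Yau pairs over $\cM$ and a dominant morphism $W\to\cM$ inducing the given family.
\end{definition}

There are two main examples. Let $R$ be an effective, relatively ample $\bQ$-Cartier $\bQ$-divisor on $X\to W$ containing no fiber and no log canonical center of a fiber. Let $0<\epsilon\ll1$ be rational.
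\begin{itemize}
\item $\cM^+$ is the normalized closure of the image of $W$ in the stack of stable pairs $(X,B+\epsilon R)$, with $B$ and $R$ marked. It is a Calabi--Yau compactification by \cite{KX,Bir}.
\item Suppose that the pairs over $W$ are klt and $R\le B$. Then $\cM^-$ is the normalized closure in the stack of marked K-semistable pairs $(X,B-\epsilon R)$. It has a projective good moduli space \cite{LXZ}, and the pairs $(X,B)$ over it form a Calabi--Yau family; see \cite{ABB,BL}.
\end{itemize}

We need two general properties. First, a point of $\cM$ over the fraction field of a discrete valuation ring extends over the ring after a finite extension \cite[App.~A]{AHH}.

Second, the Hodge $\bQ$-line bundle of the family descends to a $\bQ$-line bundle $\lambda_M$ on $M$. Indeed, log pluricanonical representations are finite \cite{FG}, so the identity component of each stabilizer acts trivially on its fiber. The stabilizers have boundedly many components, and \cite[Thm.~10.3]{Alp} applies to a power.

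\subsection{Degenerations}

\begin{definition}
A \emph{degeneration} consists of a smooth affine variety $T$, a smooth irreducible divisor $E=(t=0)$, and a family of Calabi--Yau pairs $(X,B)\to T$ which over $T\setminus E$ is pulled back from $W$.
\end{definition}

We shrink $T$ around the generic point of $E$ without comment. Since $X_E$ is reduced, $\cO_X(m(K_{X/T}+B))$ is trivial. A generator differs from the pullback of $\eta$ by a rational function on $T$. We require, as part of the definition, that this function be an $m$th power; a finite cover of $T$ achieves this. Then $\wX$ extends over $T$, and we rescale $\omega$ so that $\omega^m$ is the generator. The cover $\wX\to X$ is \'etale wherever $X$ is Gorenstein and $B$ is absent. Let $\oH$ be the canonical extension of $\bH$ to $T$, and $\ol$ the saturation of $\lambda$ in it.

We use the following standard theorem; see \cite{Ste,SZ,Kat71} for (1) and \cite[Cor.~7.2]{IKN} for (2).

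\begin{theorem}\label{thm:hodge}
Let $f\colon Z\to T$ be projective with $Z$ smooth, and let $\Delta$ be a reduced horizontal divisor such that $\Delta+Z_E$ has simple normal crossing support. Assume that $Z$ and all strata are smooth over $T\setminus E$, and that the strata inside $Z_E$ are smooth over $E$. Put $\Omega^p_Z=\Omega^p_{Z/T}(\log(\Delta+Z_E))$. Then:
\begin{enumerate}
\item $R^if_*\Omega_Z^\bullet$ is the canonical extension of the local system $H^i(Z_y\setminus\Delta_y,\bC)$;
\item the sheaves $R^qf_*\Omega^p_Z$ are locally free and commute with base change, and the Hodge to de Rham spectral sequence degenerates at $E_1$.
\end{enumerate}
\end{theorem}

The fiber $Z_E$ need not be reduced. The smoothness assumptions always hold after shrinking $T$.

\begin{construction}\label{con:res}
At a generic point of the nodal locus of $\wX_E$, the variety $\wX$ has transversal type $xy=t^k$. Blowing up singular loci, and then nodes if necessary, gives a log resolution over these points which is crepant for $(\wX,\wX_E)$. Next, blow up the closure of the complement of $\wX^\circ$ in $\wX|_{T\setminus E}$. Finally take a log resolution which preserves the simple normal crossing locus \cite[Thm.~10.45]{Kol13}.

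We obtain $Z\to\wX$ and $\Delta$ as in Theorem~\ref{thm:hodge}, with $Z_y\setminus\Delta_y=\wX_y^\circ$ for $y\notin E$. The preimage of $\Supp B$ is a divisor contained in $\Delta+Z_E$. The map $Z\to X$ is \'etale over every point of codimension at most one in $X_E$ at which $X_E$ is smooth and $B$ is absent.
\end{construction}

Let $A$ be the divisor of $\omega$ as a rational section of the line bundle $\Omega_Z^d$.

\begin{lemma}\label{lem:A}
The divisor $A$ is effective. It is absent over every point of codimension at most one in $X_E$ lying outside $\Supp B$. The form $\omega$ generates $\ol$.
\end{lemma}
\begin{proof}
The coefficients of $A$ are positive multiples of log discrepancies of $(X,B+X_E)$, so $A\ge0$. The second claim holds by construction. Thus $\omega$ is a section of the subbundle $f_*\Omega^d_Z\subset\oH$, and it is not divisible by $t$.
\end{proof}

\subsection{Infinitesimal Torelli on the boundary}

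\begin{definition}
A vector field $v$ on $T$, tangent to $E$, is \emph{stationary} if
\[
\nabla_v\ol\subset\ol+t\oH.
\]
\end{definition}

The condition is unchanged if $\bH$ is replaced by a local subsystem whose associated bundle contains $\lambda$. We write $v_E$ for the vector field induced on $E$.

\begin{theorem}\label{thm:rigid}
If $v$ is stationary, then $v_E$ lifts to a vector field on $X_E$ which is tangent to every component of $B_E$. If $G$ acts on $(X,B)$ over $T$, the lift can be chosen $G$-invariant.
\end{theorem}

\begin{proof}
\emph{Step 1: a lift with poles.} Let $\Theta_Z=T_Z(-\log(\Delta+Z_E))$, and let $\Theta\subset\Theta_Z$ be the vertical subbundle, dual to $\Omega^1_Z$. Contraction with $\omega$ is an isomorphism $\Theta(A)\simeq\Omega_Z^{d-1}$. On an affine cover $\{Z_\alpha\}$ choose lifts $v_\alpha\in\Theta_Z$ of $v$. By Griffiths' formula \cite[\S1.4]{Kat72}, the class of the cocycle $v_\alpha-v_\beta$ in
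\[
H^1(Z,\Theta(A))=H^0(T,\operatorname{Gr}_F^{d-1}\oH)
\]
is, up to sign, the image of $\nabla_v\omega$. The formula holds over $T\setminus E$, and hence over $T$ by local freeness.

Since $v$ is stationary, there is a function $c$ with
\[
\nabla_v\omega-c\,\omega\in F^{d-1}\oH\cap t\oH=tF^{d-1}\oH.
\]
So the class is divisible by $t$. Hence there are $a_\alpha\in\Theta(A)$ such that
\begin{equation}\label{eq:lift}
\xi_\alpha:=v_\alpha-a_\alpha\in\Theta_Z(A),\qquad \xi_\alpha-\xi_\beta\in t\,\Theta(A).
\end{equation}
We call such a collection a \emph{lift of $v$ modulo $t$}.

\emph{Step 2: descent.} Let $V\subset Z_E$ be the strict transform of a component of $\wX_E$. Let $D_V$ be the reduced divisor cut on $V$ by the other components of $\Delta+Z_E$. By Lemma~\ref{lem:A} we have $V\not\subset A$. So the $\xi_\alpha$ restrict to $V$ and glue to a section
\begin{equation}\label{eq:poles}
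\xi\in H^0\big(V,\,T_V(-\log D_V)(A|_V)\big).
\end{equation}
Together these form a rational vector field on $\wX_E$ lifting $v_E$. The map $\wX_E\to X_E$ is generically \'etale of degree $m$, so
\[
\bar\xi(u)=\tfrac1m\Tr\xi(u)
\]
defines a rational vector field on $X_E$ lifting $v_E$.

\emph{Step 3: regularity.} As $X_E$ is $S_2$, it suffices to work at the generic point of a prime divisor $P\subset X_E$. There are three cases.

Suppose that $X_E$ is smooth at $P$ and $P\not\subset\Supp B$. Over this point $Z\to X$ is \'etale and $A=0$, so $\bar\xi$ is regular.

Suppose that $P$ is a node. Again $A=0$ over this point. For a local function $u$ on $\wX$, the functions $\xi_\alpha(u)$ glue to a regular function on $Z_E$. It is constant on the fibers of $Z_E\to\wX_E$, which are connected and proper. So $\xi(u)$ is regular on the two branches of $\wX_E$, and its two restrictions to the node agree. Thus $\xi$ is regular on $\wX_E$. The cover is \'etale here, so $\bar\xi$ is regular too.

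Suppose that $P$ has coefficient $b\in(0,1]$ in $B_E$. Choose coordinates $x,y_2,\dots,y_d$ on $X_E$ over $E$, with $P=(x=0)$. Let $P'\subset V$ be any divisor lying over $P$, with ramification index $e$. It is a component of $D_V$, because it lies in the preimage of $\Supp B$. Up to a unit,
\[
\omega|_V=x^{1-b}\,\frac{dx}{x}\wedge dy_2\wedge\dots\wedge dy_d,
\]
so $P'$ has coefficient $e(1-b)<e$ in $A|_V$. Let $u$ be regular at $P$. By \eqref{eq:poles}, the functions $\xi(u)$ and $\xi(x)/x$ have order greater than $-e$ along every such $P'$. Their traces therefore have order greater than $-1$ along $P$, that is, they are regular. So $\bar\xi$ is regular at $P$ and tangent to $P$.

For the last statement, average $\bar\xi$ over $G$.
\end{proof}

A vector field on a reduced complex space has a local flow, which preserves every divisor to which the field is generically tangent. Since $X_E\to E$ is proper, the pairs $(X_y,B_y)$ are therefore isomorphic along the integral curves of $v_E$.

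\subsection{Semitoroidal compactifications}
We call a normal compactification of $\bD/\Gamma$ \emph{semitoroidal} if it is dominated by a toroidal compactification and dominates the Baily--Borel compactification. For type IV domains and for balls, these are the compactifications defined by Looijenga's semifans \cite{Loo}; see \cite[Thm.~5.14]{AE1}, \cite[Sec.~3]{AEH} and \cite{Oda}.

\subsection{Recognizability}
The following condition replaces the recognizability of \cite{AE1} when there are no Kulikov models.

\begin{definition}
A Calabi--Yau compactification is \emph{Hodge recognizable} if, for every degeneration induced by a morphism $T\to\cM$ extending $T\setminus E\to W\to\cM$ and every stationary $v$, the map $E\to M$ is constant along $v_E$.
\end{definition}

\begin{theorem}\label{thm:recog}
Let $\cM$ be Hodge recognizable. Let $(S,D)$ be a period model such that $W\to M$ factors through a rational map $\varphi\colon S\dashrightarrow M$.
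\begin{enumerate}
\item The normalization $S^\flat$ of the graph of $\varphi$ is the blowup of an ideal locally generated by monomials in the equations of the components of $D$. So $\varphi$ is regular on $S\setminus D$, and becomes regular on a smooth toroidal modification of $(S,D)$, which is again a period model.
\item If $\varphi$ is regular, it contracts every curve in an open stratum of $(S,D)$ along which the nilpotent orbit is locally constant.
\item If $\varphi$ is regular, then $\ol$ is numerically equivalent to $\varphi^*\lambda_M$.
\item Suppose that the family is uniformized by $\bD/\Gamma$ and that $W\to M$ factors through a rational map $\bD/\Gamma\dashrightarrow M$. Then this map is generically finite, and the normalization of $M$ in the function field of $\bD/\Gamma$ is semitoroidal.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T$ be smooth with a smooth irreducible divisor $E=(t=0)$, and let $h\colon T\to S$ be dominant with $h^{-1}(D)\subset E$. The map $\varphi h$ is regular at the generic point of $E$. We claim that for a vector field $v$ tangent to $E$,
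\begin{equation}\label{eq:star}
\nabla_v(h^*\ol)\subset h^*\ol+t\,h^*\oV
\quad\Longrightarrow\quad
\varphi h|_E\text{ is constant along }v_E.
\end{equation}
Indeed, after a finite cover and shrinking, $T\setminus E$ lifts to $W$ and the map to $\cM$ extends to a degeneration. The field $v$ lifts to this cover, which is log \'etale. As $\bV$ is unipotent, $h^*\oV$ is a subbundle of $\oH$, and $h^*\ol$ is the saturation of $\lambda$. So $v$ is stationary, and the claim follows.

(1) Let $E$ be an exceptional prime divisor of $h\colon S^\flat\to S$, and $T$ a neighborhood of its generic point. The determinant of
\[
dh\colon T_T(-\log E)\longrightarrow h^*T_S(-\log D)
\]
vanishes along $E$ to order equal to the log discrepancy of $E$ for $(S,D)$. Suppose this is positive. We find $v$ with $dh(v)\equiv0\bmod t$ and $v_E\ne0$.

If $h(E)\subset D$, take any $v\not\equiv0$ in the kernel of $dh$ modulo $t$. Writing $z_i$ for the equations of the components of $D$, we have
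\[
dh(t\partial_t)\equiv\sum\operatorname{ord}_E(z_i)\,z_i\partial_{z_i}\not\equiv0 .
\]
So $v$ is not a multiple of $t\partial_t$ modulo $t$, which means $v_E\ne0$. If $h(E)\not\subset D$, take any $v$ such that $v_E\ne0$ is tangent to the fibers of $E\to S$.

The hypothesis of \eqref{eq:star} holds for $v$, because the connection is pulled back from $S$. So both $E\to S$ and $E\to M$ are constant along $v_E$. This contradicts the finiteness of $S^\flat\to S\times M$.

Thus every exceptional divisor has log discrepancy zero, and so defines a monomial valuation of $(S,D)$. Since $S$ is smooth and $h$ is projective, there is an effective exceptional Cartier divisor $F$ with $-F$ relatively ample. For $k\gg0$, $S^\flat$ is the blowup of $h_*\cO(-kF)$. This ideal is an intersection of valuation ideals of monomial valuations, so it is monomial.

(2) Let $C$ be such a curve. Near its general point choose coordinates $z_i,w_l,s$ with $D=(\prod z_i=0)$ and $C=(z=w=0)$. Along $C$, the operator $\nabla_{z_i\partial_{z_i}}$ is a constant multiple of $N_i$. So constancy of the orbit gives rational functions $c_i$ on $C$ such that
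\[
u=\partial_s+\sum c_i\,z_i\partial_{z_i}
\]
preserves $\ol$ along $C$.

Let $T$ be the blowup of $S\times\mathbb A^1_t$ along $C\times0$, near the generic point of the exceptional divisor $E$. It has coordinates $t$, $s$, $z'_i=z_i/t$, $w_l'=w_l/t$. The field $v=\partial_s+\sum c_iz_i'\partial_{z_i'}$ maps to $u$ modulo $t$, so it satisfies the hypothesis of \eqref{eq:star}. As $\varphi h|_E$ factors through $E\to C$ and $v_E$ maps to $\partial_s$, the map $\varphi|_C$ is constant.

(3) Choose a smooth projective compactification of $W$ mapping to $S$. The pullbacks of $\ol$ and $\lambda_M$ are both identified with $\lambda$ over $W$. Along a boundary divisor, pass to a finite cover which is a degeneration over $\cM$. There both are generated by $\omega$, by Lemma~\ref{lem:A}. So the two pullbacks agree as $\bQ$-line bundles.

(4) Take for $S$ a toroidal compactification of $\bD/\Gamma'$ whose fan is $\Gamma$-invariant. By (1), $S^\flat$ is the toroidal compactification for a refinement of this fan. The refinement is $\Gamma$-invariant because $\varphi$ is. So $Y=S^\flat/(\Gamma/\Gamma')$ is a toroidal compactification of $\bD/\Gamma$ with a morphism to $M$.

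Apply (3) on a toroidal resolution of $S^\flat$. It shows that every curve contracted by $Y\to M$ is contracted in the Baily--Borel compactification. Hence $Y\to M$ is generically finite, and its Stein factorization dominates the Baily--Borel compactification. This Stein factorization is the normalization in the statement.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $(X,B)\to W$ be a family of log canonical Calabi--Yau pairs of any dimension, with an action of a finite group $G$. The following are Hodge recognizable:
\begin{enumerate}
\item[(a)] the stable pair compactification $\cM^+$, for any $R$ satisfying \eqref{eq:fix};
\item[(b)] the K-moduli compactification $\cM^-$, when the pairs are klt and $R\le B$;
\item[(c)] any Calabi--Yau compactification in which each pair $(X,B)$ occurs at only countably many points.
\end{enumerate}
Hence Theorem~\ref{thm:recog} applies to all of them. In particular, if the family is uniformized by $\bD/\Gamma$ and $W\to M$ induces a birational map $\bD/\Gamma\dashrightarrow M$, then $M$ is a semitoroidal compactification of $\bD/\Gamma$.
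\end{theorem}

\begin{proof}
Take a degeneration $T\to\cM$ and a stationary $v$. By Theorem~\ref{thm:rigid}, the pairs $(X_y,B_y)$ are isomorphic along an integral curve of $v_E$. In case (c), this curve has countable image in $M$, so the image is a point. Case (b) is a special case of (c), since a pair $(X,B)$ has only countably many markings with $R\le B$.

In case (a), the action of $G$ extends over $E$ by the uniqueness of stable limits. No $g\ne1$ fixes a component of $X_E$ pointwise. Otherwise, since $g$ has finite order and preserves $t$, it would act trivially on the tangent space to $X$ at a general point of that component, and so on $X$.

By \eqref{eq:fix}, each component of $R_E$ is therefore a component of $B_E$, or an irreducible component of the fixed locus of some $g\ne1$ on $X_E$. The flow of the $G$-invariant lift of $v_E$ preserves all of these. So the marked pairs $(X_y,B_y+\epsilon R_y)$ are isomorphic along $v_E$.
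\end{proof}

\begin{remark}
For period domains which are not Hermitian, parts (2) and (3) of Theorem~\ref{thm:recog} are the two halves of the sandwich. Part (2) says that $\varphi$ sees no more than the nilpotent orbits, which are the data recorded by the toroidal completions of Deng--Tsimerman \cite{DT}. By (3), the Stein factorization of $\varphi$ dominates the ample model of $\ol$. In the klt case this model exists by \cite{BFMT}.
\end{remark}

\section{Moduli of K3 surfaces and of quotient pairs}\label{sec:quot}

Let $\bD/\Gamma$ be the period space of lattice polarized K3 surfaces, or of K3 surfaces with a nonsymplectic group action of a fixed type \cite[Secs.~2 and 5]{AEH}. Let $\bV$ be the complexified generic transcendental lattice in the first case, and its eigenspace containing the $2$-form in the second. The domain is of type IV or a ball, and $K_\bD$ is a positive power of the Hodge line bundle.

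The kernel of the restriction from $H^2$ of a K3 surface to $H^2$ of a dense Zariski open subset is spanned by algebraic classes. So $\bV$ embeds in $\bH$, both for the $ADE$ models of the surfaces and for their quotients by a purely nonsymplectic automorphism. All these families are therefore uniformized by $\bD/\Gamma$.

\begin{corollary}\label{cor:K3}
Consider K3 surfaces with a purely nonsymplectic automorphism of order $n$ and of a fixed type $\rho$, fixing a curve $R$ of genus at least $2$. Let $X$ be the ample model of $R$, and $(Y,\frac{n-1}nC)$ its quotient. Then the normalized KSBA compactification for the pairs $(X,\epsilon R)$ and the normalized K-moduli compactification for the pairs $(Y,(\frac{n-1}n-\epsilon)C)$ are both semitoroidal compactifications of $\bD_\rho/\Gamma_\rho$.
\end{corollary}
\begin{proof}
The pair $(Y,\frac{n-1}nC)$ is klt and Calabi--Yau, $C$ is ample, and both moduli spaces are birational to $\bD_\rho/\Gamma_\rho$ \cite[Secs.~3 and 4]{AEH}. Apply Theorem~\ref{thm:main}(a) and (b).
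\end{proof}

The first half of the corollary is the theorem of \cite{AEH}.

\begin{example}
For $d=3,5,9$, consider the pairs $(\bP^d,\frac{d+1}{d+3}\sum H_i)$ with $d+3$ general unordered hyperplanes. They are cyclic quotients of Calabi--Yau $d$-folds. Their periods are those of the Deligne--Mostow system of $d+3$ points of equal weight on $\bP^1$, and identify the moduli space birationally with an arithmetic quotient of the $d$-ball \cite{SXZ}. So for $R=B$ both $M^+$ and $M^-$ are semitoroidal.
\end{example}

\begin{example}
Parts (1)--(3) of Theorem~\ref{thm:recog} hold for both compactifications of the moduli of pairs $(\bP^d,\frac{d+1}kH)$, where $H$ is a hypersurface of any degree $k>d+1$. For $d=2$, $M^+$ is the normalization of Hacking's moduli space of plane curves \cite{Hac}.
\end{example}

\section{Extensions}\label{sec:ext}

\subsection{Constant cycle curves}
An irreducible curve on a projective K3 surface is a \emph{constant cycle curve} if all its points have the same class in $\mathrm{CH}_0$. Examples are rational curves, curves fixed pointwise by a nonsymplectic automorphism of finite order, and components of the flex divisor; see \cite{Huy,AE3}. On an $ADE$ surface we apply the definition to the strict transform. We first show that these curves have no periods of their own, by an argument modeled on Mumford's \cite{Mum69}.

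\begin{lemma}\label{lem:mumford}
Let $Z$ be a smooth projective surface with a holomorphic $2$-form $\omega$. Let $j\colon C\to Z$ be a morphism from a smooth projective curve, such that the class of $j(c)$ in $\mathrm{CH}_0(Z)$ is constant on each component of $C$. If $\Sigma$ is a $2$-chain with $\partial\Sigma=j_*\gamma$ for a $1$-cycle $\gamma$ on $C$, then $\int_\Sigma\omega=\int_\kappa\omega$ for some $\kappa\in H_2(Z,\bQ)$.
\end{lemma}
\begin{proof}
It suffices to show that a multiple of $j_*\gamma$ bounds a chain on which $\omega$ has integral zero. For this we may assume $C$ connected. Fix $c_0\in C$. Rational equivalences are parameterized by countably many varieties. So there are a finite \'etale cover $p\colon C'\to C^\circ$ of a dense open subset of $C$, and morphisms $\Phi\colon C'\times\bP^1\to\Sym^kZ$ and $z\colon C'\to\Sym^{k-1}Z$, with
\[
\Phi(c,0)=jp(c)+z(c),\qquad \Phi(c,\infty)=j(c_0)+z(c).
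\]
The $2$-form induced by $\omega$ on $C'\times\bP^1$ is holomorphic \cite{Mum69}, hence zero.

A multiple of $\gamma$ is homologous to $p_*\gamma'$ for a semialgebraic cycle $\gamma'$ on $C'$. The finite correspondence $\Phi$ takes $\gamma'\times[0,\infty]$ to a chain in $Z$ with boundary $\pm j_*p_*\gamma'$, and $\omega$ has integral zero on this chain. Chains in $C$ contribute nothing, since $j^*\omega=0$.
\end{proof}

Now let $X\to T$ be a degeneration of $ADE$ K3 surfaces, with $B=0$ and $m=1$. We use the resolution $Z$ of Construction~\ref{con:res}, but put $\Delta=0$. The divisor $A$ is still effective, because $ADE$ singularities are canonical.

Let $\bV$ be the smallest local subsystem of $H^2(Z_y,\bC)$ whose associated bundle contains $\omega$. It is orthogonal to the exceptional curves, so it embeds in $\bH$. Thus the meaning of ``stationary'' is unchanged, and the proof of Theorem~\ref{thm:rigid} applies with $\Delta=0$.

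\begin{proposition}\label{prop:tangent}
Let $Q\subset X$ be a horizontal prime divisor whose general fiber consists of constant cycle curves. Let $v$ be stationary, and let $(\xi_\alpha)$ be any lift of $v$ modulo $t$. Then the induced vector field $\xi$ on $X_E$ is tangent to each component of $Q_E$ which meets the smooth locus of $X_E$.
\end{proposition}

\begin{proof}
Let $j\colon Q'\to Z$ be a log resolution of the strict transform of $Q$. After shrinking $T$, Theorem~\ref{thm:hodge} applies to $Q'\to T$ with no horizontal boundary. Since $H^1(Z_y)=0$, there is an exact sequence
\[
0\to H^1(Q'_y)\xrightarrow{\ \delta\ }H^2(Z_y,Q'_y)\to H^2(Z_y)\to H^2(Q_y'),
\]
where relative cohomology means that of the mapping cone.

Let $K$ be the cone of $\Omega^\bullet_Z\to Rj_*\Omega^\bullet_{Q'}$, shifted by $-1$, and put $\oH_{\rm rel}=R^2f_*K$. It fits in the corresponding exact sequence, whose other terms are canonical extensions. So $\oH_{\rm rel}$, with its Gauss--Manin connection, is the canonical extension of $H^2(Z_y,Q'_y)$, and $\delta$ is the inclusion of a subbundle. As $j^*\omega=0$, the form $\omega$ defines a section $\omega_{\rm rel}$ of $\oH_{\rm rel}$.

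Fix a flat family of relative cycles $\Sigma$ over a small ball in $T\setminus E$. By Lemma~\ref{lem:mumford} and Baire's theorem, a single flat class $\kappa$ satisfies $\int_\Sigma\omega=\int_\kappa\omega$ on the whole ball. So $\Sigma-\kappa$ annihilates the smallest local subsystem $\bV'$ whose associated bundle contains $\omega_{\rm rel}$. The boundaries of the cycles $\Sigma$ span $H_1(Q'_y)$, so $\bV'$ meets the image of $\delta$ trivially. Hence $\bV'\to\bV$ is an isomorphism, and stationarity gives
\begin{equation}\label{eq:rel}
\nabla_v\omega_{\rm rel}\in\cO_T\,\omega_{\rm rel}+t\oH_{\rm rel}.
\end{equation}

We now compute this derivative. For a local logarithmic lift $w$ of $v$ to $Q'$, put
\[
\nu(\xi_\alpha)=j^*\big(\iota_{\xi_\alpha-dj(w)}\,\omega\big)\in\Omega^1_{Q'}.
\]
This does not depend on $w$, since $\Omega^2_{Q'}=0$. Lift $\omega$ on $Z_\alpha$ to the absolute logarithmic form annihilated by $v_\alpha$, apply the total \v Cech differential of the cone, and contract with $v$. This is the Katz--Oda description of the connection, and it represents $\nabla_v\omega_{\rm rel}$, up to signs, by
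\[
\big(L_{v_\alpha}\omega,\ \iota_{v_\alpha-v_\beta}\omega,\ \nu(v_\alpha)\big).
\]

Subtracting the coboundary of $(\iota_{a_\alpha}\omega)$ replaces each $v_\alpha$ by $\xi_\alpha$. By \eqref{eq:lift}, the middle entry then vanishes modulo $t$. So the first entries glue to a section of $\Omega_Z^2|_{Z_E}$, which is a multiple $c\,\omega$ by base change. The last entries glue to a section $\nu$ of $\Omega^1_{Q'}|_{Q'_E}$. Thus
\[
\nabla_v\omega_{\rm rel}\equiv c\,\omega_{\rm rel}\pm\delta(\nu)\pmod t.
\]
By \eqref{eq:rel}, $\delta(\nu)$ is a multiple of $\omega_{\rm rel}$. Projecting to the cohomology of $Z$ shows that this multiple is zero. So the de Rham class of $\nu$ vanishes, and $\nu=0$ by Theorem~\ref{thm:hodge}(2).

Let $P$ be a component of $Q_E$ as in the statement. Choose a component $P'$ of $Q'_E$ which is generically finite over $P$. Near a general point of $P$ we have $Z=X$, and $\omega$ is symplectic on the fibers. So $\nu|_{P'}=0$ says that the vertical vector $\xi-dj(w)$ is tangent to the fibers of $P\to E$. Since $w$ is tangent to $P'$, the field $\xi$ is tangent to $P$.
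\end{proof}

As in \cite{AE1}, a \emph{canonical choice of polarizing divisor} on $\bD/\Gamma$ is an effective big and nef divisor $R$ which varies algebraically over a dense open subset. The space $M^+$ is formed using the ample models of $R$.

\begin{theorem}\label{thm:ccc}
Let $\bD/\Gamma$ be a period space of K3 surfaces as in Section~\ref{sec:quot}, or its cover given by a subgroup of finite index. Let $R$ be a canonical choice of polarizing divisor whose components are constant cycle curves. Then $\cM^+$ is Hodge recognizable, and the normalization of $M^+$ in the function field of $\bD/\Gamma$ is semitoroidal.

In particular, for polarized K3 surfaces of any degree, the normalized stable pair compactification defined by the flex divisor is semitoroidal.
\end{theorem}
\begin{proof}
In a degeneration over $\cM^+$, no component of $R_E$ lies in the singular locus of $X_E$. So for stationary $v$, Proposition~\ref{prop:tangent} shows that the flow of the lift of $v_E$ preserves $R_E$. This is Hodge recognizability. Now apply Theorem~\ref{thm:recog}(4). For the flex divisor, $R$ determines the polarization, so $\bD/\Gamma\dashrightarrow M^+$ is birational.
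\end{proof}

No fixed curve of genus at least $2$ is needed here. For any type of group action, fix an invariant ample class $L$ and replace $\Gamma$ by its stabilizer. Following the rational curve divisor of \cite{AE1}, let $R$ be the sum of all members of $|L|$ whose components are rational. There are finitely many, as a K3 surface is not uniruled, and at least one by the Bogomolov--Mumford theorem.

\subsection{Kulikov models}
The same argument gives the rigidity of limit curves on a fixed Kulikov surface. This is the criterion by which \cite{AEH}, following \cite{AE1}, check recognizability. Limits of curves are taken as cycles.

\begin{proposition}\label{prop:kulikov}
Let $T$ be a bidisc with coordinates $(s,t)$, and $E=(t=0)$. Let $X\to T$ be a family of Kulikov models of projective K3 surfaces, indexed by $s$, with $X_E\simeq X_0\times E$. Let $R\subset X$ be a horizontal divisor whose fibers over $T\setminus E$ consist of constant cycle curves. Then the cycles $\lim_{t\to0}R_{s,t}$ lie in one $\Aut^0(X_0)$-orbit.
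\end{proposition}
\begin{proof}
The components of $X_0$ are K\"ahler, so Theorem~\ref{thm:hodge} holds for $Z=X$ and for analytic families of curves \cite[Ch.~11]{PS}. Hence the arguments above apply, with $A=0$.

Let $N$ be the logarithm of monodromy. The mixed Hodge structure $\ker N$ is a quotient of $H^2(X_0)$ \cite[Sec.~3]{AE1}, so it is independent of $s$. By duality, so is $\operatorname{coker}N$. Thus along $E$ there is a function $c$ with
\[
\nabla_{\partial_s}\omega-c\,\omega\in F^1\cap\operatorname{im}N=NF^2,
\]
where the equality is strictness of $N$. Therefore $v=\partial_s+a(s)\,t\partial_t$ is stationary for a suitable holomorphic $a$.

Step 1 of the proof of Theorem~\ref{thm:rigid} lifts $v$ modulo $t$, over all of $E$. The flow of the lift acts through $\Aut^0(X_0)$ and preserves the double curves. By Proposition~\ref{prop:tangent}, it identifies the limit cycles for all $s$ outside a discrete set.

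For the remaining $s$, it suffices to show that the meromorphic map $y\mapsto R_y$ from $T$ to the cycle space of $X$ has no point of indeterminacy. Otherwise there is a modification $h\colon T'\to T$ with an exceptional curve $E'$ along which the limit cycle in $X_0$ varies. Near a general point of $E'$, choose coordinates $(u,\tau)$ with $t=\tau^k$. Then $dh(\partial_u)\equiv0\bmod\tau$ as a logarithmic vector field. So $\partial_u$ is stationary, and it has a lift modulo $\tau$ to $X\times_TT'$ which induces $\partial_u$ on $X_0\times E'$.

This lift extends to the standard toroidal resolution, which is again a family of Kulikov models. By Proposition~\ref{prop:tangent}, the limit cycle is independent of $u$. This is a contradiction.
\end{proof}

\subsection{Polarizations by line bundles}
Odaka \cite[Conj.~4.1]{Oda} conjectured that, for polarized irreducible holomorphic symplectic manifolds, abelian varieties and Enriques manifolds, every compactification by an Artin stack of polarized slc Calabi--Yau varieties has semitoroidal normalization. Theorem~\ref{thm:main}(c) proves the symplectic case when the stack is of finite type, with affine diagonal and a projective good moduli space.

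Indeed, slc singularities are Du Bois, so every limit has $H^1(\cO_X)=0$ and carries only countably many line bundles. In dimension $2n$, the family is uniformized by the type IV period space, with $\bV$ the $n$th symmetric power of the primitive second cohomology. The required birationality is the polarized global Torelli theorem \cite{Mar}.

\end{document}
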